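\documentclass[12pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Spec{\operatorname{Spec}}
\def\Proj{\operatorname{Proj}}
\def\Supp{\operatorname{Supp}}
\def\Sing{\operatorname{Sing}}
\def\Bl{\operatorname{Bl}}
\def\trdeg{\operatorname{trdeg}}
\def\hgt{\operatorname{ht}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
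\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}

\begin{document}
\title{On Normal Gorenstein Models of Noetherian Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Macaulayfication of a Noetherian scheme $X$ is a proper birational morphism $Y\to X$ with $Y$ Cohen-Macaulay. We prove that every reduced quasi-excellent Noetherian scheme $X$, of any dimension and characteristic, has a projective Macaulayfication which is both normal and Gorenstein, and which is an isomorphism over the locus where $X$ is normal and Gorenstein. Consequently, regular varieties have normal Gorenstein compactifications, and smooth projective varieties over number fields have normal Gorenstein integral models. The only case of resolution of singularities that we use is that of surfaces. The Cohen-Macaulay property comes from a splitting of local cohomology in the derived category.
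\end{abstract}

\section{Introduction}

Let $(R,\fm)$ be a Noetherian local ring and $M$ a finitely generated $R$-module. When $M$ is not Cohen-Macaulay, much of its structure is still visible through parameters which annihilate its lower local cohomology modules. Modulo such a parameter, the long exact sequence of local cohomology breaks into short exact sequences. This is the mechanism behind the p-standard systems of parameters of N.~T.~Cuong \cite{C}, and behind the study of sequentially generalized Cohen-Macaulay modules through dd-sequences by N.~T.~Cuong and D.~T.~Cuong \cite[Lemmas 4.2 and 6.1]{CC}. Its main geometric application is the problem of Faltings \cite{Fa}, which asks for a Cohen-Macaulay birational model as a substitute for a resolution of singularities. Kawasaki \cite{Ka} constructed such models from p-standard systems of parameters. \v Cesnavi\v cius \cite{Ce} constructed them for all quasi-excellent Noetherian schemes, without changing the Cohen-Macaulay locus. These models need not be normal. After early work of Brodmann \cite{Br} on isolated non-Cohen-Macaulay points, normal Macaulayfications were obtained recently by MacBrough \cite{MB}.

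A regular scheme has a further property on which adjunction and intersection theory depend: its canonical divisor is Cartier. For a normal Cohen-Macaulay variety this is the Gorenstein property. It cannot be combined with normality just by normalizing, since every normal projective variety over an algebraically closed field is the normalization of a hypersurface. Our main result (Theorem \ref{main}) is that the three properties can always be achieved together.

\medskip
\noindent{\it Every reduced quasi-excellent Noetherian scheme $X$ admits a projective birational morphism $Y\to X$ such that $Y$ is normal and Gorenstein, and which is an isomorphism over the open set where $X$ is normal and Gorenstein.}
\medskip

Resolution of singularities gives normal Gorenstein models in characteristic zero \cite{Te} and in dimension at most three \cite{CP}, although it preserves only the regular locus. To our knowledge, the existence of such models in all dimensions and characteristics is new, even for projective varieties and without the condition on the locus. We claim no novelty for the existence of normal Cohen-Macaulay models. We have not compared Section 5 with the proof in \cite{MB}, and the two may overlap; that paper is not used here.

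We now describe the contents of the sections.

In Section 2 we reduce the theorem to a problem about the closed fibre of a blow-up of a complete local ring. This reduction follows Temkin \cite{Te} and \v Cesnavi\v cius \cite{Ce}. We also prove two Bertini lemmas valid over any residue field, by the methods of Flenner \cite{Fl}, Trivedi \cite{Tr} and Poonen \cite{Po}.

In Section 3 we obtain the Gorenstein property in codimension two (Theorem \ref{G2}). The difficulty is that resolving the points of codimension two creates new ones. We avoid it by resolving one surface section and replacing the whole closed fibre by a kind of cone over the closed fibre of that surface. The vertex of the cone has codimension at least three. The underlying picture is the classical degeneration to the cone over a linear section \cite{Pi}.

In Section 4 we make the canonical sheaf invertible by blowing up a pencil with one member supported on the closed fibre. Using the closed fibre as one of the hypersurfaces is an idea of \cite{Ce}.

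In Section 5 we blow up at most $d-2$ further pencils, where $d$ is the dimension. They keep the model normal and its canonical sheaf invertible. A derived form of the short exact sequences of \cite{CC} shows that, after $j$ steps, the non-Cohen-Macaulay locus is empty or has dimension at least $j$. By normality its dimension is at most $d-3$, so it disappears.

Section 6 contains the main theorem and its consequences.

\section{Preliminary}

All schemes are Noetherian. We say that a scheme has property $(G)$ if it is normal and Gorenstein. It has property $(G_2)$ if it is normal and its local rings of dimension at most two are Gorenstein. Both properties ascend along regular morphisms and descend along faithfully flat ones \cite[\S 23]{Ma}. On a quasi-excellent scheme the normal locus is open, and so is the Gorenstein locus \cite{GM}. Hence $(G)$ is an open condition. So is $(G_2)$, because it fails exactly on the non-normal locus and on those components of the non-Gorenstein locus which have codimension at most two.

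Until the end of Section 5, $(R,\fm,k)$ denotes a complete normal local domain of dimension $d\geqslant 2$, and $P=\Spec R\setminus\{\fm\}$. We fix an ideal $I\neq 0$, and denote by $U$ the part of the blow-up $\Bl_I R$ which lies over $P$. We always assume that $U$ is normal.

\begin{definition}
A {\it model} of $U$ is a blow-up $Y=\Bl_JR$, where $J$ is an ideal which agrees on $P$ with $I^M$ for some $M>0$. Thus $Y|_P=U$. If $\fm\cO_Y$ is invertible, we denote the corresponding Cartier divisor by $F$.
\end{definition}

A model is not required to dominate $\Bl_IR$. For a point $y$ of the closed fibre of a model $Y$, the dimension formula \cite[Theorem 15.6]{Ma} reads
\begin{equation}\label{dim}
\dim\cO_{Y,y}=d-\trdeg_k\kappa(y)=d-\dim\overline{\{y\}}.
\end{equation}
In particular $\dim Y=d$ and $\dim U\leqslant d-1$.

\begin{lemma}\label{models}
The normalization of a model is a model. So is the blow-up of a model along a subscheme supported on the closed fibre.
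\end{lemma}
\begin{proof}
Let $Y'$ be the new scheme. In both cases $Y'$ is integral and projective over $R$, and $Y'|_P=U$. Moreover there is an ample invertible ideal $\cL\subseteq\cO_{Y'}$ with $\cL|_U=I^M\cO_U$ for some $M>0$. Indeed, if the given model is $\Bl_JR$, we take $J\cO_{Y'}$ in the first case. In the second we take $J^n\fb\cO_{Y'}$, where $\fb$ is the ideal blown up and $n\gg0$. Since $R$ is normal, $J'=\Gamma(Y',\cL^e)$ is an ideal of $R$. For $e\gg0$ we have $\Bl_{J'}R=Y'$ and $J'|_P=I^{Me}|_P$.
\end{proof}

\begin{proposition}\label{local}
Let $\mathcal P$ be one of the properties $(G)$, $(G_2)$. Assume that for all $R$ and $I$ such that $U$ has $\mathcal P$, some model of $U$ has $\mathcal P$. Then every normal quasi-excellent scheme $X$ has a blow-up with property $\mathcal P$ whose centre lies in the closed set $N$ where $\mathcal P$ fails for $X$.
\end{proposition}
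\begin{proof}
We may assume that $X$ is integral. For a coherent ideal $\cI$ with $V(\cI)\subseteq N$, let $B(\cI)\subseteq N$ be the image of the locus where $\mathcal P$ fails for $\Bl_\cI X$. This set is closed. Choose $\cI$ with $B(\cI)$ minimal, and suppose that $B(\cI)$ has a generic point $x$.

Put $A=\cO_{X,x}$, $R=\widehat A$ and $I=\cI_xR$. Then $\dim R\geqslant2$. As $A\to R$ is regular, $R$ is normal and $U$ has $\mathcal P$. Let $\Bl_JR$ be a model with $\mathcal P$, where $J|_P=I^M|_P$. For some $n$ we have
$$\fm_x^n\cI_x^MR\subseteq J\subseteq(\cI_x^M:\fm_x^n)R.$$
The module $(\cI_x^M:\fm_x^n)/\fm_x^n\cI_x^M$ has finite length, so $J=J_0R$ for an ideal $J_0$ of $A$. By descent $\Bl_{J_0}A$ has $\mathcal P$.

Spread $J_0$ out to a neighbourhood of $x$ on which it agrees with $\cI^M$ outside $\overline{\{x\}}$. Glue it with $\cI^M$ on $X\setminus\overline{\{x\}}$, and extend the result to a coherent ideal $\cJ$ of $\cO_X$. Then $V(\cJ)\subseteq N$ and $B(\cJ)\subseteq B(\cI)\setminus\{x\}$, contrary to the choice of $\cI$. Hence $B(\cI)$ is empty.
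\end{proof}

We need two Bertini lemmas, one on $U$ and one on the closed fibre. We regard the elements of $I$ as sections of the invertible sheaf $I\cO_U$.

\begin{lemma}\label{bertini1}
Given finitely many closed subschemes $V\subseteq U$, there is $x\in I$ whose local equation does not belong to $\fm_{V,y}^2$, for every $V$ and every $y\in V$.
\end{lemma}
\begin{proof}
Write $R$ as a quotient of $Q=\Lambda_0[[X_1,\ldots,X_\nu]]$, where $\Lambda_0$ is a field or a Cohen ring. Let $s_0,\ldots,s_n$ generate $I$, and let $p$ be the characteristic of $k$. If the conclusion holds at $y$ for a subscheme of $V$, it holds at $y$ for $V$. We may therefore stratify, and assume that each $V$ is integral, locally closed and contained in a chart $s_j\neq0$, and that $p$ is zero or invertible on $V$.

Then $V$ is open in $\Spec Q[Z_1,\ldots,Z_n]/\fq$ for a prime $\fq$, where the $Z_l$ represent the fractions $s_l/s_j$, $l\neq j$. Let $\Omega$ be the quotient of $\cO_V^{\nu+n}$ by the gradients, with respect to $X$ and $Z$, of the elements of $\fq$. The gradient induces a derivation $\partial:\cO_V\to\Omega$. By Noetherian induction we can choose the strata so that $\Omega$ is free. Since $\fq$ is generically generated by $\hgt\fq$ elements,
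$$\operatorname{rank}\Omega\geqslant\nu+n-\hgt\fq\geqslant\dim V.$$
The last inequality holds because a prime of $Q[Z]$ which does not lie over the maximal ideal of $Q$ has height at most $\nu+n$.

For $x\in I$ put $\sigma(x)=(x/s_j,\partial(x/s_j))$, a section of $\cO_V\oplus\Omega$. It suffices to find $x$ such that $\sigma(x)$ has no zero on any stratum. The bundle $\cO_V\oplus\Omega$ has rank greater than $\dim V$, and it is generated by the sections $\sigma(s_l)$ and $\sigma(X_\mu s_l)$.

Consider either all strata of characteristic zero, with $\Lambda$ the image of $\mathbb Z$ in $R$, or all strata of characteristic $p>0$, with $\Lambda$ the subring of $R$ generated by the $p$-th powers. On these strata $\sigma$ is $\Lambda$-linear. Given finitely many of their points, $\Lambda$ has an infinite subset which maps injectively to each of the residue fields. In the second case one takes the powers of $\lambda^p$, where $\lambda\in\fm$ vanishes at none of the points.

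\smallskip
{\it Claim.} If $g_0,\ldots,g_L\in I$ and the $\sigma(g_l)$ generate the bundles on these strata, then $\sigma(x)$ has no zero on them for some $x\in g_0+\sum_{l>0}\Lambda g_l$.
\smallskip

Let $D_i$ be the closed subset of the disjoint union of the strata where the $\sigma(g_l)$ span a space of dimension at most $i$. Then
\begin{equation*}
\dim D_i<i\quad\text{for }0\leqslant i\leqslant L.\tag{$*$}
\end{equation*}
We show that, if $L>0$, condition $(*)$ passes to a shorter list $g_l+c_lg_L$, $0\leqslant l<L$, with $c_l\in\Lambda$. The new $D_i$ is contained in the old $D_{i+1}$, which has dimension at most $i$ for $i<L$. Let $y$ be the generic point of an $i$-dimensional component of $D_{i+1}$. At $y$ the span has dimension exactly $i+1\leqslant L$, so there is a nontrivial relation $\sum\alpha_l\sigma(g_l)(y)=0$. The span at $y$ is unchanged provided $\sum_{l<L}\alpha_lc_l\neq\alpha_L$. These finitely many conditions can be satisfied simultaneously in $\Lambda$, and then $(*)$ holds for the shorter list. For $L=0$, condition $(*)$ is the Claim.

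If $p=0$ we are done. If $p>0$, we first apply the Claim to the strata of characteristic $p$ and obtain an element $x_0$. We then apply it to the remaining strata, with $g_0=x_0$ and the generators $ps_l$, $pX_\mu s_l$. The second step changes nothing on the strata where $p=0$.
\end{proof}

\begin{lemma}\label{bertini2}
Let $E$ be a reduced projective $k$-scheme of pure dimension at least two, with an ample invertible sheaf $\cO(1)$. Let $\cG$ be a coherent sheaf which is invertible outside a closed set $Z$ of codimension at least two. Let $\Sigma$ be a finite set of points of codimension at most one. Then for infinitely many $e>0$ there is $b\in\Gamma(E,\cG(e))$ which vanishes at no point of $\Sigma$, and which does not lie in $\fm_y^2\cG(e)_y$ for any point $y$ of codimension one.
\end{lemma}
\begin{proof}
Enlarge $\Sigma$ so that it contains the generic points and the singular points of codimension one. In characteristic zero the lemma follows from the classical Bertini theorem on the smooth locus of $E\setminus Z$.

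Let the characteristic be $p>0$. Sections of large degree can be prescribed on any finite subscheme. In particular they can be made nonzero at finitely many given points outside $Z$, by prescribing their values at closed specializations. Choose $b_0\in\Gamma(\cG(pe_0))$ with no zero in $\Sigma$, and then add its zeros of codimension one to $\Sigma$. On each component of $E$ pick a closed point outside $Z$ at which $E$ is regular and $b_0\neq0$. Choose $b_1\in\Gamma(\cG(pe_1))$ which vanishes to order exactly one at these points and has no zero in $\Sigma$.

Work on the regular part of $E\setminus(Z\cup V(b_0))$. After trivializing $\cO(1)$ on a finite affine cover, $f=b_1/b_0$ is a function which is not a $p$-th power at any generic point. The cover $z^p=f$ is thus generically regular, and has only finitely many singular points of codimension one. Add their images to $\Sigma$. For $y\notin\Sigma$ of codimension one we then have
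\begin{equation}\label{pth}
f+\varphi^p\notin\fm_y^2\quad\text{for all }\varphi\in\cO_{E,y}.
\end{equation}
Finally choose $h\in\Gamma(\cO(e_2))$, $e_2>0$, with no zero in $\Sigma$, and add its zeros of codimension one to $\Sigma$. For $m\gg0$ put
$$b=h^{pm}b_1+g^pb_0,\qquad g\in\Gamma(\cO(me_2+e_1-e_0)).$$
By (\ref{pth}), $b$ has the required property at the points of codimension one outside $\Sigma$. At a point of $\Sigma$ where $b_0$ vanishes, neither $h$ nor $b_1$ does. For every other point of $\Sigma$, pick a closed specialization outside $Z\cup V(b_0)$. We require $g$ to be zero there if $hb_1$ is nonzero, and nonzero otherwise. Then $b$ has no zero in $\Sigma$.
\end{proof}

\section{The Gorenstein property in codimension two}

The purpose of this section is to achieve $(G_2)$. We start with a lemma which says that a sufficiently thin tube around a regular subscheme is regular, whatever the singularities of the ambient ring.

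\begin{lemma}\label{tube}
Let $B$ be a universally catenary Noetherian domain. Let $\fp$ be an ideal such that $B/\fp$ is regular and all minimal primes of $\fp$ have height $r$. Assume that $u^c\fp\subseteq(\xi_1,\ldots,\xi_r)\subseteq\fp$ for some $0\neq u\in B$ and $c\geqslant0$. Put $\tau_i=\xi_i/u^{c+2}$ and $C=B[\tau_1,\ldots,\tau_r]$. Let $t$ be a prime of $C$ containing $u$, and $w=t\cap B$. Then $\fp\subseteq w$ and $C_t$ is regular. Moreover, if $z_1,\ldots,z_e\in B_w$ lift a regular system of parameters of $(B/\fp)_w$, then $wC_t=(z_1,\ldots,z_e)C_t$.
\end{lemma}
\begin{proof}
The hypothesis gives $\fp C\subseteq u^2C$, so $\fp\subseteq w$. Hence
$$u\in wC_t\subseteq(z_1,\ldots,z_e,u^2)C_t.$$
It follows that $u\in(z_1,\ldots,z_e)C_t$, and so $wC_t=(z_1,\ldots,z_e)C_t$. Let $\delta$ be the transcendence degree of $\kappa(t)$ over $\kappa(w)$. The fibre ring $C\otimes_B\kappa(w)$ is a quotient of a polynomial ring in $r$ variables, so the maximal ideal of $C_t/wC_t$ is generated by $r-\delta$ elements. Thus $tC_t$ is generated by $e+r-\delta$ elements. On the other hand $\dim B_w=e+r$, and the dimension formula gives $\dim C_t=e+r-\delta$.
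\end{proof}

\begin{proposition}\label{cone}
If $U$ has property $(G_2)$, then so does some model of $U$.
\end{proposition}
\begin{proof}
Put $r=d-2$.

{\it Step 1. A regular surface.} We choose $x_1,\ldots,x_r\in I$ successively. Let $U_i\subseteq U$ be the zero scheme of the sections $x_1,\ldots,x_i$, with $U_0=U$. We take $x_{i+1}$ from Lemma \ref{bertini1}, applied to $U_i$ and to $(U_i\cap\Sing U)_{\rm red}$. Then $U_i\setminus\Sing U$ is regular of pure codimension $i$. Since $U$ is normal, $\dim\Sing U\leqslant d-3$, and so $\dim(U_i\cap\Sing U)\leqslant d-3-i$. Therefore $S=U_r$ is regular of pure codimension $r$, or empty.

The reduced closure of $S$ in $\Bl_{\fm I}R$ has dimension at most two. By \cite[Theorem 0.1]{CJS}, a reduced excellent scheme of dimension at most two becomes regular after finitely many blow-ups, each with centre in the singular locus. Here these centres lie in the closed fibre. Blowing up the same centres in the ambient scheme, we get a model $W$ in which the closure $\overline S$ of $S$ is regular, and on which $\fm\cO_W$ and $H=I\cO_W$ are invertible. If $d=2$, then $W=\overline S$ and the proof is finished. Assume $d\geqslant3$.

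Locally on $W$, let $u$ generate $\fm\cO_W$, let $h$ generate $H$, and let $\fp$ be the ideal of $\overline S$. The elements $\xi_i=x_i/h$ lie in $\fp$ and generate it after inverting $u$. So there is an integer $c$ such that $u^c\fp\subseteq(\xi_1,\ldots,\xi_r)$ everywhere on $W$. Put
$$N=c+2,\qquad \tau_i=\frac{x_i}{hu^N},\qquad T=\Spec_W\cO_W[\tau_1,\ldots,\tau_r].$$
By Lemma \ref{tube}, $T$ is regular along its closed fibre, and this fibre maps into $\overline S$.

{\it Step 2. The model.} By the construction of $W$, there is an effective Cartier divisor $G$, whose support is the closed fibre, such that $H^M(-G)$ is very ample for some $M$. Since $H$ is globally generated, this remains true for all larger $M$. Let $q$ be a local equation of $G$. We take $M$ large and invertible in $k$. Then the ideal $J=\Gamma(W,H^M(-G))$ satisfies $J|_P=I^M|_P$ and $\Bl_JR=W$. Also there is $y\in(\fm^NI)^M$ such that
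$$\eta=y/(hu^N)^M$$
vanishes at no generic point of the closed fibre of $\overline S$. Indeed, this is a nonvanishing condition at finitely many points of $\Bl_{\fm^NI}R$, imposed on a section of a high power of an ample sheaf. Put
$$I'=(x_1^M-y,\ \ldots,\ x_r^M-y)+\fm^{NM}J,$$
and let $Y$ be the normalization of $\Bl_{I'}R$. Since $I'|_P=I^M|_P$, Lemma \ref{models} shows that $Y$ is a model.

Let $Y^\circ\subseteq Y$ be the preimage of the union of the charts $\Spec R[I'/g]$ with $0\neq g\in\fm^{NM}J$. The part of the closed fibre of $\Bl_{I'}R$ outside these charts embeds in $\PP^{r-1}_k$, by the coordinates $x_i^M-y$. By (\ref{dim}), the points of the closed fibre of $Y$ outside $Y^\circ$ have codimension at least $d-(r-1)=3$. It remains to prove that $Y^\circ$ is Gorenstein along its closed fibre.

{\it Step 3. The open set $Y^\circ$.} Put $\theta_i=\tau_i^M-\eta$. The blow-up of $\fm^{NM}J$ is $W$, and on $W$ this ideal is locally generated by $(hu^N)^Mq$. Hence $Y^\circ$ is the normalization of $\Spec_W\cO_W[\theta_1/q,\ldots,\theta_r/q]$. The $\tau_i$ are integral over this algebra, so $Y^\circ$ is also the normalization of
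$$T'=\Spec_T\cO_T[\theta_1/q,\ldots,\theta_r/q].$$

Let $t\in T$ be a common zero of $q,\theta_1,\ldots,\theta_r$. Its image $w$ lies in the closed fibre of $\overline S$, and $\kappa(t)$ is algebraic over $\kappa(w)$. Therefore
\begin{equation}\label{height}
\dim\cO_{T,t}=\dim\cO_{W,w}=r+\dim\cO_{\overline S,w}\geqslant r+1.
\end{equation}
This holds for every common zero, so $q,\theta_1,\ldots,\theta_r$ is a regular sequence in the regular ring $\cO_{T,t}$. Thus the coordinate ring of $T'$ over $\cO_{T,t}$ is the complete intersection
$$C'=\cO_{T,t}[X_1,\ldots,X_r]/(qX_1-\theta_1,\ldots,qX_r-\theta_r).$$

We show that $C'$ is normal. As $C'[1/q]$ is regular, we need only consider the minimal primes of $qC'$. They are the extensions of the minimal primes of $(q,\theta_1,\ldots,\theta_r)$, so we may assume that $\dim\cO_{T,t}=r+1$. By (\ref{height}), $w$ is then a generic point of the closed fibre of $\overline S$. Thus $\eta(w)\neq0$, and Lemma \ref{tube} shows that $\fm_w\cO_{T,t}$ is generated by a single element $z$. The algebra
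$$\kappa(w)[X_1,\ldots,X_r]/(X_1^M-\eta(w),\ldots,X_r^M-\eta(w))$$
is a product of fields. Hence $\fm_t=(z,\theta_1,\ldots,\theta_r)$. In $C'$ we have $\theta_i\in qC'\subseteq zC'$, so the prime $\fm_tC'$ is principal. By Serre's criterion $C'$ is normal.

Therefore $Y^\circ$ and $T'$ have the same local rings along the closed fibre, and these rings are Gorenstein.
\end{proof}

Propositions \ref{local} and \ref{cone} together give the main result of this section.

\begin{theorem}\label{G2}
Every normal quasi-excellent scheme has a blow-up with property $(G_2)$ whose centre lies in the locus where $(G_2)$ fails.
\end{theorem}

\begin{remark}
The model in Proposition \ref{cone} need not dominate any model given in advance. Theorem \ref{G2}, applied to a given normal model, produces one that does. We use it in this way in Proposition \ref{canonical}.
\end{remark}

\section{The canonical sheaf}

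In this section and the next we assume $d\geqslant3$. We use duality as in \cite{Ha}. For a projective morphism $f:Y\to\Spec R$ we put $\omega_Y^\bullet=f^!\omega_R^\bullet$, where $\omega_R^\bullet$ is the normalized dualizing complex. If $Y$ is a normal model, its canonical sheaf $\omega_Y=H^{-d}(\omega_Y^\bullet)$ is reflexive of rank one.

We first describe the modification which will be used from now on. It depends on the following data:
\begin{itemize}
\item a normal model $Y$ on which $\fm\cO_Y$ is invertible, and an ample invertible sheaf $\cN$ on $Y$;
\item a closed subset $Z$ of the closed fibre with $\dim Z\leqslant d-3$, and a coherent ideal $\fa$ with $V(\fa)\subseteq Z$;
\item an effective Weil divisor $D$ which is supported on the closed fibre and is Cartier outside $Z$.
\end{itemize}
Let $a$ be the canonical section of $\cO_Y(D)$. For $e>0$, let $\PP\to Y$ be the $\PP^1$-bundle associated with $\cO_Y\oplus\cN^e$. Its homogeneous coordinates $T_0$, $T_1$ are sections of $\cO_\PP(1)$ and $\cO_\PP(1)\otimes\cN^e$. For $b\in\Gamma(Y,\fa\cO_Y(D)\otimes\cN^e)$, the equation
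\begin{equation}\label{pencil}
aT_1-bT_0=0
\end{equation}
defines over $U$ a copy of $U$. Let $\Phi\subseteq\PP$ be its reduced closure, and let $Y'$ be the normalization of $\Phi$.

\begin{lemma}\label{step}
The integer $e$ and the section $b$ can be chosen so that the following hold.

(i) $Y'$ is a model, and $\Phi$ is regular in codimension one.

(ii) Over the open set where $D$ is Cartier, $\Phi$ is the Cartier divisor defined by (\ref{pencil}).

(iii) If the reflexive sheaf $\omega_Y(D)$ is invertible, then so is $\omega_{Y'}$.
\end{lemma}
\begin{proof}
Let $E$ be the reduced closed fibre of $Y$. It has pure dimension $d-1$. Let $\Sigma$ consist of the generic points of $E$ and the points of $E$ which are singular points of codimension two of $Y$. Apply Lemma \ref{bertini2} to the restriction of $\fa\cO_Y(D)$ to $E$. For large $e$ the resulting section lifts to a section $b$ on $Y$. The union of $Z$ and the common zeros of $a$ and $b$ then has dimension at most $d-2$.

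Over the Cartier locus of $D$, the divisor (\ref{pencil}) therefore has a closed fibre of dimension at most $d-1$. So none of its components lies in the closed fibre. As a Cartier divisor on a normal scheme, it has no embedded points. It is thus integral, which proves (ii).

The preimage of $Z$ in $\PP$ has dimension at most $d-2$. Hence a point $v$ of codimension one of $\Phi$ in the closed fibre lies over a point $y\notin Z$ of codimension at most two. If $a$ or $b$ is nonzero at $y$, then $\Phi\to Y$ is an isomorphism near $y$, and $v$ and $y$ are regular points. Otherwise $y$ has codimension two, $\cO_{Y,y}$ is regular and $b\notin\fm_y^2$. In this case $v$ is the generic point of the fibre $\PP^1_{\kappa(y)}$. The equation $a(T_1/T_0)-b$ is not in the square of the maximal ideal of $\cO_{\PP,v}$, so $\Phi$ is regular at $v$. Since $U$ is normal, $\Phi$ is regular in codimension one. We have also seen that all its points of codimension one lie over regular points of $Y$.

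Take $c$ with $cF\geqslant D$. Then $\Phi$ is the blow-up of $Y$ in the ideal
$$\cO_Y(-cF)\cdot\big(\cO_Y+(b/a)\cN^{-e}\big),$$
which is the unit ideal on $U$. So $Y'$ is a model by Lemma \ref{models}, and (i) follows.

By adjunction, $\omega_{Y'}$ agrees outside a closed set of codimension at least two with the pull-back of
$$\omega_Y(D)\otimes\cN^e\otimes\cO_\PP(1)\otimes\omega_{\PP/Y}.$$
Under the hypothesis of (iii) this sheaf is invertible. Since $\omega_{Y'}$ is reflexive and $Y'$ is normal, the two sheaves are isomorphic on $Y'$.
\end{proof}

\begin{proposition}\label{canonical}
If $U$ has property $(G)$, then it has a normal model $Y$ such that $\fm\cO_Y$ and $\omega_Y$ are invertible.
\end{proposition}
\begin{proof}
Start with the normalization of $\Bl_{\fm I}R$, and regard its canonical sheaf as a fractional ideal $\mathfrak w$. The ideal $\mathfrak w\mathfrak w^{-1}$ is the unit ideal on $U$. On its normalized blow-up this product becomes invertible, and hence so does the factor $\mathfrak w$. We obtain a normal model on which $\omega_U$ extends to an invertible sheaf.

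Apply Theorem \ref{G2} to this model. The centre lies in the closed fibre, so the result is a model $Y$ with property $(G_2)$. The ideal $\fm\cO_Y$ is invertible, and by pull-back there is an invertible sheaf $\cL$ on $Y$ with $\cL|_U\cong\omega_U$. Thus $\omega_Y\cong\cL(-D)$ for a Weil divisor $D$ supported on the closed fibre. After twisting $\cL$ by a multiple of $F$, we may assume that $D$ is effective. By $(G_2)$ and (\ref{dim}), the set $Z$ where $D$ is not Cartier has dimension at most $d-3$. Now Lemma \ref{step}, with $\fa=\cO_Y$, gives the required model.
\end{proof}

\section{The deficiency complex}

It remains to obtain the Cohen-Macaulay property without losing what has been gained. For this we follow the modules of deficiency through a sequence of pencils, keeping them together as one complex.

On a projective $R$-scheme, or on an open subset of one, we write $\DD=R\mathcal Hom(-,\omega^\bullet)$. If $\cF$ is a coherent sheaf whose support has dimension at most $n$, then $\DD\cF$ has no cohomology in degrees below $-n$. We put
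$$K_n(\cF)=H^{-n}(\DD\cF),\qquad\Delta_n(\cF)=\tau^{>-n}\DD\cF,$$
where $\tau$ now denotes truncation. At a closed point $y$, the cohomology modules of $\Delta_n(\cF)$ are dual to the local cohomology modules $H^i_{\fm_y}(\cF_y)$ with $i<n$.

The first lemma is the usual relation between a module and its canonical module (cf.\ \cite{Sc}).

\begin{lemma}\label{dual}
$\Delta_n(K_n(\cF))\cong\tau^{>-n}\big((\DD\Delta_n(\cF))[n+1]\big)$.
\end{lemma}
\begin{proof}
Dualizing and shifting the triangle $K_n(\cF)[n]\to\DD\cF\to\Delta_n(\cF)$ gives a triangle
$$\cF[n]\longrightarrow\DD K_n(\cF)\longrightarrow(\DD\Delta_n(\cF))[n+1].$$
The second map is an isomorphism on cohomology in degrees greater than $-n$.
\end{proof}

The second is a derived form of the short exact sequences in \cite[Lemmas 4.2 and 6.1]{CC}. For the splitting of such sequences of modules, see Cuong and Quy \cite{CQ}.

\begin{lemma}\label{split}
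Let $\cF$ be a coherent sheaf whose support has dimension at most $n+1$, and let $M$ be its module of sections on an affine open set. Let $\gamma$ be an injective endomorphism of $M$ which induces the zero morphism on $\Delta_{n+1}(M)$ in the derived category. Then
$$\Delta_n(M/\gamma M)\cong\tau^{>-n}\big(\Delta_{n+1}(M)\oplus\Delta_{n+1}(M)[-1]\big).$$
\end{lemma}
\begin{proof}
Represent $\omega^\bullet$ by a complex of injective modules. Then $\gamma$ acts by chain maps on $\DD M$ and on its truncations. For any of these complexes $C$, let $C_\gamma$ be the cone of $\gamma$ shifted by $-1$. We have $(\DD M)_\gamma\cong\DD(M/\gamma M)$, and so there is a triangle
$$(K_{n+1}(M)[n+1])_\gamma\longrightarrow\DD(M/\gamma M)\longrightarrow\Delta_{n+1}(M)_\gamma.$$
The first term has cohomology only in degrees $-n-1$ and $-n$. Hence the second map becomes an isomorphism after applying $\tau^{>-n}$. By hypothesis the last term is isomorphic to $\Delta_{n+1}(M)\oplus\Delta_{n+1}(M)[-1]$.
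\end{proof}

\begin{definition}
Let $p:\PP\to Y$ be a tower of $\PP^1$-bundles over a model $Y$. A bounded complex $C$ on $\PP$ with coherent cohomology is {\it extended} if, locally on $\PP$, it is isomorphic in the derived category to the pull-back of a bounded complex with coherent cohomology on an open subset of $Y$.
\end{definition}

\begin{remark}\label{ext}
(i) Extended complexes are stable under shifts, finite direct sums and pull-back to a further $\PP^1$-bundle. They are stable under truncation because $p$ is flat. They are stable under $\DD$ because $\omega_\PP^\bullet$ is locally a shift of $p^*\omega_Y^\bullet$.

(ii) The support of an extended complex $C$ meets each fibre of $p$ in an open and closed subset. The fibres are connected, so $\Supp C=p^{-1}(Z)$ for a closed subset $Z$ of $Y$.
\end{remark}

\begin{theorem}\label{localmain}
If $U$ has property $(G)$, then so does some model of $U$.
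\end{theorem}
\begin{proof}
Let $Y$ be the model given by Proposition \ref{canonical}. We construct a tower of $\PP^1$-bundles $\cdots\to\PP_1\to\PP_0=Y$, normal models $Y_j$, and finite $R$-morphisms $\varphi_j:Y_j\to\PP_j$. Writing $\cA_j=\varphi_{j*}\cO_{Y_j}$, we require that
\begin{equation}\label{inductive}
\omega_{Y_j}\text{ is invertible and }\Delta_d(\cA_j)\text{ is extended.}
\end{equation}
For $j=0$ we take $Y_0=Y$, and the second condition is empty.

Suppose that $Y_j$ has been constructed, and let $p_j:\PP_j\to Y$ be the projection. By duality for the finite morphism $\varphi_j$, the support of $\Delta_d(\cA_j)$ is the image of the non-Cohen-Macaulay locus of $Y_j$. This locus lies in the closed fibre, and its dimension is at most $d-3$ because $Y_j$ is normal. By Remark \ref{ext}, the support equals $p_j^{-1}(Z_j)$ for a closed subset $Z_j$ of the closed fibre of $Y$. If $Z_j$ is empty, then $Y_j$ is Cohen-Macaulay with invertible canonical sheaf. It is therefore Gorenstein, and we stop. Otherwise
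$$j\leqslant j+\dim Z_j=\dim p_j^{-1}(Z_j)\leqslant d-3.$$
So the process stops for some $j\leqslant d-2$, and we only have to construct $Y_{j+1}$ when $Z_j\neq\emptyset$.

Fix a finite affine cover of $\PP_j$. On each member, the endomorphisms of $\Delta_d(\cA_j)$ in the derived category form a finitely generated module supported on $p_j^{-1}(Z_j)$. Hence some power $\fa\subseteq\cO_Y$ of the ideal of $Z_j$ annihilates all these modules. Choose $c$ with $\fm^c\cO_Y\subseteq\fa$, and an ample invertible sheaf $\cN$ on $\PP_j$. We apply Lemma \ref{step} to $Y_j$ with the data
$$\varphi_j^*\cN,\qquad Z=\varphi_j^{-1}p_j^{-1}(Z_j),\qquad\fa\cO_{Y_j},\qquad D=cF.$$
It gives $e$, $b$, $\Phi$ and a normal model $Y_{j+1}$ whose canonical sheaf is invertible. Let $\pi:\PP_{j+1}\to\PP_j$ be the $\PP^1$-bundle associated with $\cO\oplus\cN^e$. Then $\Phi$ is a Cartier divisor on $\PP_{j+1}\times_{\PP_j}Y_j$, and the composition $\varphi_{j+1}:Y_{j+1}\to\Phi\to\PP_{j+1}$ is finite. Let $\cF$ be the direct image of $\cO_\Phi$ on $\PP_{j+1}$.

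We first show that $\Delta_d(\cF)$ is extended. Take a small affine open subset of $\PP_{j+1}$ lying over a member of our cover, and let $M$ be the algebra of sections of $\pi^*\cA_j$ on it. There $\cF$ corresponds to $M/\gamma M$, where $\gamma=aT_1-bT_0$ is a nonzerodivisor. Moreover
$$\Delta_{d+1}(M)\cong\pi^*\Delta_d(\cA_j)[1],$$
so the sections of $\fa$ act as zero on $\Delta_{d+1}(M)$. By the choice of $c$ and $b$ we have $\gamma\in\fa M$. Write $\gamma=\sum g_lm_l$ with $g_l\in\fa$ and $m_l\in M$. Multiplication by $m_l$ is an endomorphism of $M$, and the functor $\Delta_{d+1}$ is linear. Thus $\gamma$ induces $\sum g_l\Delta_{d+1}(m_l)=0$. By Lemma \ref{split} and Remark \ref{ext}, $\Delta_d(\cF)$ is extended.

Lemma \ref{dual} now shows that $\Delta_d(K_d(\cF))$ is extended. Since $\Phi$ is regular in codimension one, the cokernel of the inclusion $\cF\subseteq\cA_{j+1}$ has dimension at most $d-2$. Therefore
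$$K_d(\cF)\cong K_d(\cA_{j+1})\cong\varphi_{j+1\,*}\,\omega_{Y_{j+1}}.$$
As $\omega_{Y_{j+1}}$ is invertible and $\varphi_{j+1}$ is finite, the last sheaf is locally isomorphic to $\cA_{j+1}$. Hence $\Delta_d(\cA_{j+1})$ is extended, and (\ref{inductive}) holds for $j+1$.
\end{proof}

\section{Normal Gorenstein models}

We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Let $X$ be a reduced quasi-excellent Noetherian scheme. There is a projective birational morphism $Y\to X$ such that $Y$ is normal and Gorenstein, and which is an isomorphism over the open set where $X$ is normal and Gorenstein. If $X$ is normal, then $Y$ can be taken to be a blow-up of $X$ with centre in the non-Gorenstein locus.
\end{theorem}
\begin{proof}
The normalization of $X$ is finite over $X$ and is an isomorphism over the normal locus. So we may assume that $X$ is normal. We apply Proposition \ref{local} with $\mathcal P=(G)$. Its hypothesis is Theorem \ref{localmain} for $d\geqslant3$. For $d=2$ the properties $(G)$ and $(G_2)$ coincide, and it is Proposition \ref{cone}.
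\end{proof}

Applying the theorem to a blow-up of $X$ gives principalization of ideals. In particular, every blow-up of $X$ with nowhere dense centre is dominated by a normal Gorenstein model.

\begin{corollary}\label{principal}
Let $X$ be as in Theorem \ref{main}, and let $\cI$ be a coherent ideal whose zero set is nowhere dense. There is a projective birational morphism $Y\to X$ such that $Y$ is normal and Gorenstein and $\cI\cO_Y$ is invertible. It is an isomorphism over the normal Gorenstein locus of $X\setminus V(\cI)$.
\end{corollary}

\begin{corollary}
Let $S$ be a quasi-excellent Noetherian scheme, and let $X$ be a normal Gorenstein scheme, separated and of finite type over $S$. Then $X$ is a dense open subscheme of a proper normal Gorenstein $S$-scheme, in which its complement is the support of a Cartier divisor.
\end{corollary}
\begin{proof}
By Nagata's compactification theorem, $X$ is dense and open in a reduced proper $S$-scheme. Apply Corollary \ref{principal} to the ideal of the complement.
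\end{proof}

\begin{corollary}
Let $A$ be an excellent Dedekind domain with fraction field $K$. Every projective normal Gorenstein $K$-scheme, in particular every smooth projective one, is the generic fibre of a flat projective $A$-scheme which is normal and Gorenstein.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to the reduced closure of the scheme in a projective space over $A$. The generic fibre is unchanged. The result is reduced and all its components dominate $\Spec A$, so it is flat over $A$.
\end{proof}

We end with the statement of the theorem for local rings.

\begin{corollary}
Let $(A,\fm)$ be a quasi-excellent normal local domain. There is an ideal $I\neq0$ whose zero set is the non-Gorenstein locus of $A$, such that the Rees algebra $A[It]$ is normal and $\Proj A[It]$ is Gorenstein. In particular, if $\fm$ is the only prime at which $A$ is not Gorenstein, then $I$ is $\fm$-primary.
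\end{corollary}
\begin{proof}
Let $Y=\Bl_JA$ be the blow-up given by Theorem \ref{main}. The set $V(J)$ lies in the non-Gorenstein locus. It equals this locus, because $Y\to\Spec A$ is an isomorphism outside $V(J)$. For $n\gg0$ we have $J^n=\Gamma(Y,J^n\cO_Y)$, and this ideal is integrally closed since $Y$ is normal. So a sufficiently high power of $J$ has the required properties.
\end{proof}

\end{document}
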